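\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}
\newtheorem*{conjj}{Conjecture}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newtheorem{ex}{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\cO}{\mathcal O}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cK}{\mathcal K}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Eigenbundles and Osserman Manifolds of Dimension Sixteen}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Osserman conjectured that a Riemannian manifold whose Jacobi operator has
constant eigenvalues on the unit tangent bundle is flat or locally rank-one
symmetric. After the work of Chi and Nikolayevsky only dimension $16$ was
left, and there Nikolayevsky reduced the problem to an algebraic conjecture:
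every Osserman curvature tensor on $\R^{16}$ has a Clifford structure or a
Cayley structure. We prove this algebraic conjecture. The Osserman conjecture
therefore holds in every dimension.
\end{abstract}

\maketitle

Throughout, $V=\R^{16}$, and the inner product $\ip{\ }{\ }$ is extended
bilinearly to $V_\C$. A vector $x$ is \emph{null} if $\ip xx=0$, and a
subspace is \emph{isotropic} if all its vectors are null. We write
$\PP=\PP(V_\C)$, and $Q\subset\PP$ for the quadric of null points. A nonzero
vector and the point it represents are denoted by the same letter.
``Generic'' refers to the Zariski topology.

An algebraic curvature tensor will be identified with its \emph{Jacobi
operator}. This is a symmetric endomorphism $J(x)$ of $V$, homogeneous
quadratic in $x$, with $J(x)x=0$. If $J(x,y)$ is its polarization, then
\begin{equation}\label{sym}
J(x,y)z+J(y,z)x+J(z,x)y=0,\qquad \ip{J(x)y}{y}=\ip{J(y)x}{x}.
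\end{equation}
We call $J$ \emph{Osserman} if the eigenvalues of $J(x)$ on $x^\perp$, with
their multiplicities, are the same for all unit $x\in V$. The round sphere
gives $I(x)y=\ip xx y-\ip xy x$.

A \emph{quadratic projector} is a Jacobi operator $P$ with
$P(x)^2=\ip xx P(x)$. We call it \emph{linear} if
$$P(x)y=\sum_i\ip{A_ix}{y}A_ix$$
for some anticommuting orthogonal complex structures $A_i$. We call it
\emph{octonionic} if, for some isometry $V\cong\mathbb O^2$, the space
$\R x\oplus\im P(x)$ is the octonion line through $x$ for every $x\ne0$. The
operator $J$ has a \emph{Clifford structure} if
$J(x)y=\lambda I(x)y+\sum\mu_i\ip{A_ix}{y}A_ix$ with $A_i$ as above. It has a
\emph{Cayley structure} if $J=\lambda I+\mu P$ with $P$ octonionic. The Cayley
plane corresponds to $I+3P$.

A Riemannian manifold is called Osserman if the eigenvalues of its Jacobi
operator are constant on the unit tangent bundle. Osserman \cite{Os}
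conjectured that such a manifold is flat or locally rank-one symmetric. Chi
\cite{Chi} proved this in dimension $4$ and in dimensions not divisible by $4$.
Gilkey, Swann, and Vanhecke \cite{GSV} proposed to classify the possible
curvature tensors first and to use the second Bianchi identity afterwards.
Nikolayevsky \cite{N1,N2,N3} carried this out in all the remaining dimensions
except $16$. In dimension $16$ he completed the second step \cite{N5} and left
the first as the following conjecture.

\begin{conjj}[Nikolayevsky]
Every Osserman curvature tensor on $\R^{16}$ has a Clifford structure or a
Cayley structure.
\end{conjj}

\begin{rem}\label{reduction}
The result of \cite{N5} that we use is this. If the conjecture above is true,
then every Osserman manifold of dimension $16$ is flat or locally rank-one
symmetric, and every connected smooth $16$-manifold whose Weyl tensor is
Osserman at each point is locally conformal to a Euclidean space or to a
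rank-one symmetric space.
\end{rem}

\begin{rem}
The best earlier result known to us in dimension $16$ assumes that no
eigenvalue has multiplicity $7$, $8$, or $9$ \cite{N4}. Even the case of two
eigenvalues, with the multiplicities $7$ and $8$ of the Cayley plane, is
excluded in \cite{N1}. Several tools below come from this earlier work. The use
of vector fields on spheres is due to Chi. Lemma \ref{top}(i), the
factorization of $J$ through linear maps, and the aim of dividing $J(x)^2$ by
$\ip xx$ go back to Nikolayevsky. The symmetry in Lemma \ref{fac}(ii) is a case
of Raki\'c's duality principle \cite{Ra}.
\end{rem}

We prove the conjecture with no assumption on the multiplicities. There are
two algebraic theorems, and the third theorem combines them.

\begin{thm}\label{quad}
Let $J$ be an Osserman operator on $\R^{16}$. The projector onto each
eigenspace of $J(x)$ in $x^\perp$ is the restriction to the unit sphere of a
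quadratic projector.
\end{thm}

\begin{thm}\label{proj}
Let $P$ be a quadratic projector on $\R^{16}$. If its rank is at most $6$, then
$P$ is linear. If its rank is $7$, then $P$ is linear, or $I-P$ is linear, or
$P$ is octonionic.
\end{thm}

\begin{thm}\label{main}
Every Osserman curvature tensor on $\R^{16}$ has a Clifford structure or a
Cayley structure. Consequently both conclusions of Remark \ref{reduction}
hold, and the Osserman conjecture is true in all dimensions.
\end{thm}

The plan has a parallel in Gong's note \cite{Gong} on elliptic boundary conditions.
There one must decide whether a spectral subbundle of a symbol, over a sphere
bundle, comes from the base. This is done by a rank bound, which the polynomial
nature of the symbol imposes, and by showing that in the resulting range a
stable invariant is the only obstruction. We treat $J(x)$ as a symbol. Our rank
bound is Lemma \ref{rank}: a varying eigenspace needs more room than Adams's
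theorem leaves, except in one borderline case. The small rank also brings the
image of $J$ into a range where one Chern class is the only obstruction to
triviality (Lemmas \ref{bal} and \ref{sheaf}). No theorem of \cite{Gong} is
needed. The borderline case and the Cayley plane are handled by means of the
jumping lines of this image.

Let $\gamma$ be the tautological line bundle on a real projective space, and
put $t=w_1(\gamma)$.

\begin{lem}\label{top}
Let $J$ be Osserman, and let $E_\alpha$ be the eigenbundles of $J(x)|x^\perp$
over $\R P^{15}$, of ranks $m_\alpha$. Then

{\rm(i)} some $m_\alpha$ is at least $7$;

{\rm(ii)} the total Stiefel--Whitney class of each $E_\alpha\otimes\gamma$ is $1$.
\end{lem}

\begin{proof}
(i) The clutching class of $TS^{15}$ in $\pi_{14}(SO(15))$ is the sum of those
of the $E_\alpha$. If all $m_\alpha\le6$, then each summand comes from $SO(6)$,
and so does the sum. Then $S^{15}$ has nine independent vector fields, whereas
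it has at most eight \cite{Ad}.

(ii) We have $\prod w(E_\alpha)=(1+t)^{-1}=(1+t)^{15}$ modulo $t^{16}$. Since
$\deg w(E_\alpha)\le m_\alpha$ and $\sum m_\alpha=15$, the equality holds in
$\mathbb F_2[t]$. Thus $w(E_\alpha)=(1+t)^{m_\alpha}$, which is equivalent to
the claim.
\end{proof}

By (i), after subtracting a multiple of $I$, an Osserman operator has rank at
most $8$. \emph{From now on $J$ is Osserman of rank $\nu$, with
$1\le\nu\le8$.} The minimal and characteristic polynomials of $J(x)$ give
polynomial identities in $x$. Hence $J(x)$ has rank at most $\nu$ for all
$x\in V_\C$, and it is diagonalizable of rank $\nu$ when $x$ is not null.

Let $U\subset\PP$ be the open set where the rank is $\nu$, and let
$Z=\PP\setminus U\subset Q$. For $x\in U$ put
$$E_x=\im J(x),\qquad K_x=\ker J(x)=E_x^\perp,\qquad
\Lambda_x(J(x)p,J(x)q)=\ip{J(x)p}{q}.$$
Then $x\in K_x$, and $\Lambda_x$ is a nondegenerate form on $E_x$. The inner
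product is nondegenerate on $K_x$ when $x$ is not null. For real $x$ we use the
same notation for the real forms of these spaces.

\begin{lem}\label{fac}
{\rm(i)} Let $S(s)=S_0+sS_1+s^2S_2$ be symmetric matrices of constant rank near
$s=0$. Define $\Lambda$ on $\im S_0$ by $\Lambda(S_0p,S_0q)=\ip{S_0p}{q}$. If
$S_0k=0$, then $S_1k\in\im S_0$ and $\ip{S_2k}{k}=\Lambda(S_1k,S_1k)$.

{\rm(ii)} Let $x\in U$. There are linear maps $M^x_a:E_x\to V_\C$, depending
linearly on $a\in K_x$ and real when $x,a$ are real, such that $M^x_x$ is the
inclusion and
$$J(a)=M^x_a(M^x_a)^*,$$
the adjoint being taken with respect to $\Lambda_x$. Moreover $J(y)z=0$ for all
$y,z$ in the span of $x$ and $a$. In particular, if $a\in U$, then $x\in K_a$
and $M^x_a$ is an isomorphism onto $E_a$.
\end{lem}

\begin{proof}
(i) Extend $k$ to a curve $k(s)\in\ker S(s)$, with derivative $k'$ at $0$. The
terms of first order in $S(s)k(s)=0$ give $S_1k=-S_0k'$. Those of second order,
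paired with $k$, give $\ip{S_2k}{k}=-\ip{S_1k}{k'}=\ip{S_0k'}{k'}$.

(ii) Put $T_az=-2J(x,z)a$. Apply (i) to $J(x+sz)$ and $k=a$, and use
\eqref{sym}. We get $T_az\in E_x$ and $\ip{J(a)z}{z}=\Lambda_x(T_az,T_az)$. Let
$M^x_a$ be the adjoint of $T_a$. By \eqref{sym}, $T_x=J(x)$, so $M^x_x$ is the
inclusion. Since $T_ax=0$, we have $J(a)x=0$. Then \eqref{sym} gives
$J(x,a)x=J(x,a)a=0$, and the rest follows.
\end{proof}

We say that $J$ \emph{factorizes} on a subspace $W\subset V$ if
$J(a)=M_aM_a^*$ for $a\in W$. Here $M_a:F\to V$ is to be linear in $a$, and $F$
is a real space of dimension $\nu$ with a nondegenerate symmetric form
$\Lambda$. By Lemma \ref{fac}, $J$ factorizes on every real $K_x$, which has
dimension $16-\nu$.

\begin{lem}\label{rank}
Suppose that $J$ factorizes on $W$, that $\dim W\ge8$, and that
$J(\zeta)^2\ne0$ for some null $\zeta\in W_\C$. Then $\dim W=8$. Moreover, for
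some $w\in F$ and $\mu\ne0$, the quadratic form
$$a\longmapsto\mu^{-1}|M_aw|^2-|a|^2\Lambda(w,w)$$
on $W$ is positive semidefinite of rank $2$, $4$, or $6$.
\end{lem}

\begin{proof}
For $a\neq 0$ the injective map $M_a$ carries $G(a)=M_a^*M_a$ to $J(a)|E_a$.
So $G(a)$ has constant nonzero eigenvalues $\mu_\alpha$ on the unit sphere of
$W$. Its eigenspaces $F_\alpha(a)$ are orthogonal both for $\Lambda$ and for
$|M_a\cdot|^2$. Over the real projective space of $W$ they form bundles
$F_\alpha\cong E_\alpha\otimes\gamma$, so $w(F_\alpha)=1$.

If no $F_\alpha(a)$ depended on $a$, then $G(a)$, and with it
$J(a)^2=M_aG(a)M_a^*$, would be divisible by $\ip aa$. So some eigenspaces
vary. Their sum $F'$ does not depend on $a$, being the $\Lambda$-orthogonal
complement of the others. Among the eigenvalues on $F'$ choose $\mu=\mu_1$ with
$1/\mu$ largest, and define on $F'$
$$b_a(w,w)=\mu^{-1}|M_aw|^2-|a|^2\Lambda(w,w)
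=\sum_\alpha(\mu^{-1}-\mu_\alpha^{-1})|M_aw_\alpha|^2,$$
where $w_\alpha$ is the component of $w$ in $F_\alpha(a)$. This form is
nonnegative, with radical $F_1(a)$. The images of the $b_a$ in $(F')^*$
therefore form a bundle $N\cong(F'/F_1)^*$ of rank $d\le7$, and $w(N)=1$.

Choose $w$ lying in some, but not all, of the spaces $F_1(a)$. The
semidefinite form $a\mapsto b_a(w,w)$ has rank $c\ge1$ and a kernel $W_0$ of
dimension $l\ge1$, with $l+c=\dim W$. The section $b_a(w,\cdot)/|a|^2$ of $N$
vanishes exactly on the projective space $\R P^{l-1}$ of $W_0$. Let
$0\neq a\in W_0$ and $a'\notin W_0$. Since $b_{a'}(w,w)>0$, Lemma \ref{fac}(i),
applied to $b_{a+sa'}$, shows that the derivative of the section at $a$ in the
direction $a'$ is not zero.

Thus the normal bundle $c\gamma$ of $\R P^{l-1}$ embeds in $N$. The quotient
$N'$ has rank $d-c$, and
$$w(N')=(1+t)^{-c}\equiv(1+t)^{8-c}\pmod{t^8}.$$
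The class $w_{d-c}(N')$ pushes forward to $w_d(N)=0$. As $d<\dim W$, it
vanishes. So $w_i(N')=0$ for every $i\ge d-c$.

If $\dim W\ge9$, then $8-c\le l-1$, and $w_{8-c}(N')=t^{8-c}\ne0$, a
contradiction. Hence $\dim W=8$. Now $7-c=l-1$, and
$0=w_{7-c}(N')=(8-c)t^{7-c}$ shows that $c$ is even.
\end{proof}

We next use coherent sheaves on $\PP$. A reflexive sheaf is locally free
outside codimension $3$, and its Chern classes $c_1,c_2$ are the integers
computed on a generic plane. Call a reflexive sheaf \emph{balanced} if it is
trivial on a generic line. A \emph{jumping line} is a line in the locally free
locus on which the sheaf is not trivial. The next lemma is standard; compare
\cite{Ba}.

\begin{lem}\label{bal}
Let $\cG$ be balanced. Then $c_2(\cG)\ge0$, with equality only if $\cG$ is
trivial. The closure of the set of jumping lines supports a divisor of degree
$c_2(\cG)$ on the Grassmannian, whose multiplicity at a jumping line $L$ is at
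least $h^0(\cG(-1)|L)$.
\end{lem}

\begin{proof}
On a generic plane we have $h^0(\cG(-1))=h^2(\cG(-1))=0$ and
$\chi(\cG(-1))=-c_2$. So $c_2=h^1(\cG(-1))\ge0$. If $c_2=0$, a trivialization
on a line extends to sections on the plane. Their determinant is a nonzero
constant, so $\cG$ is trivial on the plane. A reflexive sheaf on $\PP^n$,
$n\ge3$, is a sum of line bundles as soon as its restriction to one hyperplane
is \cite{AY}. Applying this along a generic flag, we see that $\cG$ is trivial.

The lines that leave the locally free locus have codimension at least $2$. On
the others, the cohomology of $\cG(-1)|L$ is computed locally by a square
matrix of corank $h^0(\cG(-1)|L)$. Its determinant defines the divisor. Blow up
a point of a generic plane and project to the pencil of lines through it. The
Leray spectral sequence shows that the degree on this pencil is
$-\chi(\cG(-1))=c_2$.
\end{proof}

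Let $\cE\subset\cO^{16}$ be the saturation of the image of $J$, and let
$\cK\subset\cO^{16}$ be the kernel of $J$. Both are reflexive, with fibres
$E_x$ and $K_x$ on $U$. Put $\cF=\cE(1)$, and let $\Sigma\subset Z$ be the set
where $\cF$ is not locally free. The forms $\Lambda_x$ define a nondegenerate
$\cO$-valued symmetric form on $\cF|U$. A global section of $\cF$ is a linear
vector field $Ax$ with values in $E_x$. By Lemma \ref{fac}, $M^x$ trivializes
$\cF$ on $\PP(K_x)\cap U$.

\begin{lem}\label{sheaf}
{\rm(i)} $\cF$ is balanced, and $Z$ has codimension at least $2$.

{\rm(ii)} Suppose that $\cF$ is not trivial. Its reduced jumping divisor has a
real equation $\theta(a\wedge b)$, of even degree in the Pl\"ucker coordinates,
which is nonnegative on real lines. Also $c_2(\cF)\ge2\deg\theta\ge4$.

{\rm(iii)} If $\nu=8$, then $\cK(1)$ is balanced and
$c_2(\cF)+c_2(\cK(1))\le8$. If equality holds, $\cK$ is a subbundle of
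$\cO^{16}$ outside codimension $3$.
\end{lem}

\begin{proof}
(i) For a real line $L$, let $j(L)$ be the dimension of the intersection of the
spaces $E_a$ over the real points $a\in L$. Suppose that $a,z$ span $L$ and
that $w\ne0$ is a real vector in this intersection. For $k\in K_a$ choose
$k(s)\in K_{a+sz}$ as in Lemma \ref{fac}. Differentiating $\ip w{k(s)}=0$
gives $\ip{M^a_kw}{z}=0$. The map $k\mapsto M^a_kw$ is injective on the real
space $K_a$, because $M^a_k$ is injective for real $k\ne0$. So $z$ lies in a
subspace of dimension $\nu$, which contains $a$ and is determined by $a$ and
$w$.

The triples $(a,\R w,L)$ thus form a semialgebraic set of dimension at most
$15+(\nu-1)+(\nu-2)\le28$. The fibre over $L$ has dimension $j(L)$. Hence
\begin{equation}\label{count}
\dim_\R\{L:\ j(L)\ge j\}\le28-j\qquad(j\ge1).
\end{equation}
The real Grassmannian has dimension $28$. On a generic real line we therefore
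have $\cE=\bigoplus\cO(-a_i)$ with all $a_i\ge1$. On the other hand $J$ factors
as
$$\cO(-2)^{16}\longrightarrow\cE^*(-2)\longrightarrow\cE\longrightarrow\cO^{16},$$
and the middle map is generically invertible. Its determinant shows that
$\sum a_i\le\nu$. So all $a_i=1$, the determinant is constant, and the line
lies in $U$. This proves (i). It also shows that the middle map is invertible,
and the form on $\cF$ nondegenerate, everywhere outside $\Sigma$.

(ii) In a connected family of orthogonal bundles on $\PP^1$, the parity of
$h^0(\cF(-1))$ is constant \cite{Mu}. So $h^0(\cF(-1)|L)\ge2$ on every jumping
line, and Lemma \ref{bal} gives $c_2(\cF)\ge2\deg\theta>0$. The divisor is
invariant under conjugation, so $\theta$ can be taken real.

A real jumping line in $U$ has $j(L)\ge2$. A real line meeting $Z$ is spanned
by $\zeta$ and $\bar\zeta$ for some $\zeta\in Z$, and $\dim_\R Z\le26$. By
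\eqref{count}, the real zeros of $\theta$ have codimension at least $2$. They
cannot disconnect the Grassmannian of oriented real lines. Hence $\theta$ has
constant sign there, and its degree is even.

(iii) Here $\cK$ has rank $8$ and $c_1=-8$. If $\cK|L$ has a section on a real
line $L\subset U$, this is a constant vector $x$, which we may take real. Then
$L\subset\PP(K_x)$. Such lines depend on at most $15+12=27$ real parameters. So
$\cK=\cO(-1)^8$ on a generic line. On a generic plane there is an exact
sequence
$$0\to\cK\to\cO^{16}\to\cE^*\to\mathcal C\to0,$$
where $\mathcal C$ has finite length. Taking $\mathrm{ch}_2$, we find that this
length is $(4-c_2(\cK(1)))+(4-c_2(\cF))$. If it is zero, then
$\cO^{16}\to\cE^*$ is a surjection of bundles outside codimension $3$.
\end{proof}

Let $r$ be the rank of the inner product on $K_\zeta$ for generic $\zeta\in Q$.
The radical is $K_\zeta\cap E_\zeta$, so $r\ge16-2\nu$. Put
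$$B=\{(x,\zeta):\ x\in\PP\setminus Q,\ \zeta\in Q\cap\PP(K_x)\}.$$
This is a bundle of smooth quadrics of dimension $14-\nu$ over
$\PP\setminus Q$, so it is smooth and irreducible. Let $\pi:B\to Q$ be the
second projection. Its fibre over $\zeta\in Q\cap U$ is
$\PP(K_\zeta)\setminus Q$. Hence $\pi$ is dominant if $r>0$, and in that case
\begin{equation}\label{avoid}
\parbox{0.8\textwidth}{each proper closed subset of $Q$ meets $\PP(K_x)$ in
codimension at least $2$, for generic $x$.}
\end{equation}

A \emph{limit kernel} at $\zeta\in Q$ is a limit of spaces $K_a$ with $a\in U$
tending to $\zeta$. It contains $\zeta$, and by Lemma \ref{fac} each of its
vectors $x$ satisfies $J(x)\zeta=0$. Therefore
\begin{equation}\label{limit}
\text{if }\zeta\notin\pi(B),\text{ then every limit kernel at }\zeta
\text{ is isotropic.}
\end{equation}
Call a prime divisor of $B$ \emph{exceptional} if its image has codimension at
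least $2$ in $Q$. We shall use the Klein--Nagata theorem \cite[\S11]{Fo}: over
a field of characteristic zero, the ring of a nondegenerate quadratic cone in
at least five variables is factorial.

\begin{lem}\label{exc}
{\rm(i)} Suppose that $r>0$ and that $\cF$ is not trivial. For generic $x$, the
set $\Sigma\cap\PP(K_x)$ has a component of codimension $2$ in $\PP(K_x)$. If
$\deg\theta=2$, there is a nonzero linear form $h_x$ on $K_x$ such that the
null points of $\ker h_x$ lie in $\Sigma$ and, for $a,b\in K_x$,
\begin{equation}\label{chow}
\theta(a\wedge b)=\ip{h_x(a)b-h_x(b)a}{h_x(a)b-h_x(b)a}.
\end{equation}

{\rm(ii)} $B$ has no exceptional divisor if $\nu\le6$, and at most one if
$\nu=7$.
\end{lem}

\begin{proof}
(i) By \eqref{avoid}, the trivialization $M^x$ is defined outside codimension
$2$ in $\PP(K_x)$. It therefore extends to $\PP(K_x)\setminus\Sigma$. Among the
lines of $\PP(K_x)$, the form $\theta$ can then vanish only on those meeting
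$\Sigma$. So its restriction is a nonzero product of Chow forms of components
of $\Sigma\cap\PP(K_x)$ of codimension $2$. These components are divisors on
the quadric $Q\cap\PP(K_x)$, hence are cut out by hypersurfaces. If
$\deg\theta=2$, the product is the Chow form of one hyperplane section, which
is \eqref{chow}.

(ii) Isotropic subspaces have dimension at most $8$, so $\pi$ is surjective by
\eqref{limit}. The class group of $\PP\setminus Q$ has order $2$, and that of
the generic quadric fibre is generated by the hyperplane class. Thus, for
distinct exceptional divisors $D_i$, there are sections $f_i$ of powers of
$\pi^*\cO_Q(1)$ with divisors $2D_i$. They restrict to units on the generic
fibre of $\pi$.

These units are multiplicatively independent modulo $\C(Q)^*$. Indeed, suppose
that $\prod f_i^{e_i}=\pi^*f$. By surjectivity, each prime divisor of $Q$ is
dominated by a prime divisor of $B$, and the latter is not exceptional. So $f$
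has divisor zero, and all $e_i=0$.

The generic fibre of $\pi$ is the complement of a quadric of rank $r$ in a
projective space. Its units modulo constants form a group of rank at most $1$,
and of rank $0$ if $r\ge3$. Since $r\ge16-2\nu$, the claim follows.
\end{proof}

\begin{proof}[The Proof of Theorem \ref{quad}]
It is enough to show that $J(\zeta)^2=0$ on $Q$. Indeed, assume this, and
suppose that $J^k=\ip xx^{k-1}J_k$ with $J_k$ quadratic. By continuity
$\im J_k(x)\subset E_x$ on $U$. So $JJ_k$ vanishes on $Q$, and
$J^{k+1}=\ip xx^kJ_{k+1}$ with $J_{k+1}$ quadratic. On the unit sphere, the
projectors for the nonzero eigenvalues are linear combinations of the $J^k$,
$k\ge1$. The remaining projector is $I$ minus their sum.

Suppose then that $J(\zeta)^2\ne0$ for generic $\zeta\in Q$, so that $E_\zeta$
is not isotropic. Then $r>0$: this is automatic if $\nu\le7$, and if $\nu=8$ an
isotropic $K_\zeta$ would equal $K_\zeta^\perp=E_\zeta$. Thus $\pi$ is
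dominant, and
\begin{equation}\label{bad}
J^2\text{ does not vanish on the null cone of }K_x,\text{ for generic real }x.
\end{equation}
Lemma \ref{rank} now gives $\nu=8$. We reach a contradiction in three steps.

\smallskip
\emph{Step 1. $\cF$ has no nonzero section, and $\deg\theta=2$.}
If $\cF$ has a nonzero section, it has a real one, $Ay$. The number
$\kappa=\Lambda_y(Ay,Ay)$ is constant. Hence the symmetric matrix
$$S(y)=\begin{pmatrix}J(y)&Ay\\(Ay)^T&\kappa\end{pmatrix}$$
has rank $8$ for all real $y\ne0$. Take a generic real $x$. As $Ax\ne0$, the
kernel of $S(x)$ projects isomorphically onto a subspace $W\subset V$ of
dimension $9$, and $W\supset K_x$. For $a\in W$ let $k_a\in\ker S(x)$ be its
lift. Write $S(x+sz)=S(x)+sS_1(z)+s^2S_2(z)$, where $S_2(z)=J(z)\oplus0$. By
\eqref{sym} and Lemma \ref{fac}(i),
$$\ip{J(a)z}{z}=\ip{S_2(z)k_a}{k_a}=\Lambda(S_1(z)k_a,S_1(z)k_a).$$
So $J$ factorizes on $W$, contrary to \eqref{bad} and Lemma \ref{rank}.

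In particular $\cF$ is not trivial. Neither is $\cK(1)$: by \eqref{avoid} a
generic line of $\PP(K_x)$ lies in $U$, and $x$ is a section of $\cK$ on it.
Lemmas \ref{bal} and \ref{sheaf} give $c_2(\cF)\le7$, and then $\deg\theta=2$.

\smallskip
\emph{Step 2. We have $r\le2$.}
Suppose that $r\ge3$. Let $U'\subset U$ be the set of $x$ for which the inner
product has rank at least $3$ on $K_x$. Its complement is a proper closed
subset of $Q$. For $x\in U'$, a symmetric form $H$ on $K_x$ is determined by
the function
$$H(a,a)\ip bb+H(b,b)\ip aa-2H(a,b)\ip ab.$$
To see this, evaluate on pairs from an orthonormal triple. By \eqref{chow},
the forms $H_x=h_x\otimes h_x$ thus extend to a regular section of
$\mathrm{Sym}^2\cK^*$ over $U'$, of rank at most one. For real $x$ they are
real and nonnegative, because $\theta$ is.

The function $q(a)=H_a(a,a)$ is homogeneous of degree $2$ and regular outside
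codimension $2$, so it is a quadratic form. For generic $a$, the function
$x\mapsto H_x(a,a)$ on $\PP(K_a)$ is regular outside codimension $2$, by
\eqref{avoid}. It is therefore constant, and $H_x=q|K_x$. Hence $q$ is
nonnegative and not zero, and its kernel $V_0\subset V$ meets every real $K_x$
in dimension at least $7$. The pairs of real points $(x,a)$ with
$a\in K_x\cap V_0$ form a set of dimension at least $15+6$. For fixed $a$, the
point $x$ lies in $\PP(K_a)$, of dimension $7$. It follows that $V_0$ is a
hyperplane. Put $Y=Q\cap\PP(V_{0,\C})$, a smooth quadric of dimension $13$.

We claim that $\pi(B)$ misses the generic point of $Y$. Consider
$$\Gamma_0=\{(x,a):\ x\notin Q,\ a\in\PP(K_x\cap V_{0,\C})\}.$$
All its components have dimension $21$. The part where $a$ is null is a proper
closed subset of $B$, so has dimension at most $20$. The rest is open in a
$\PP^7$-bundle over $\PP(V_{0,\C})\setminus Q$. Thus $\Gamma_0$ is irreducible.
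Consequently the inclusion $K_x\subset V_{0,\C}$ cannot hold along a
hypersurface of $\PP\setminus Q$. Every component of the divisor $\pi^{-1}(Y)$
therefore dominates $\PP\setminus Q$. By Lemma \ref{exc}(i) it is mapped into
$\Sigma$, and $\dim\Sigma\le12$. This proves the claim.

Let $\Gamma\subset\PP\times\PP$ be the closure of
$\{(y,x):y\in U,\ x\in\PP(K_y)\}$. Its fibre over $y\in U$ is $\PP(K_y)$. By
Lemma \ref{fac}(ii) and continuity, if $\Gamma$ contains a pair of distinct
points, it contains all pairs of points on the line joining them. By the claim
and \eqref{limit}, a limit kernel at a generic $\zeta\in Y$ is isotropic of
dimension $8$. It cannot lie in the nondegenerate $15$-dimensional space
$V_{0,\C}$. So the set
$$\{(\zeta,x)\in\Gamma:\ \zeta\in Y,\ x\in Q\setminus Y,\ \ip\zeta x=0\}$$
has a component $T$ of dimension at least $13+7$ that dominates $Y$.

Let $T'$ be the closure of the set of pairs $(y,x)$ with $(\zeta,x)\in T$ and
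$y$ on the line $\zeta x$. It is irreducible and lies in
$\Gamma\cap(Q\times Q)$. Its dimension is at least $21$, since the line meets
$Y$ only at $\zeta$. Its first projection properly contains $Y$, so is all of
$Q$. The generic fibre of this projection has dimension at least $7$ and lies
in $\PP(K_y)\cap Q$. Hence $K_y$ is isotropic for generic $y\in Q$. This
contradicts $r>0$.

\smallskip
\emph{Step 3. Construction of a section of $\cF$.}
At a generic point $(x,\zeta)$ of $B$ we have $x\in K_\zeta$ and
$\ip x\zeta\ne0$. So the null vector $\zeta$ is not in the radical
$R_\zeta=K_\zeta\cap E_\zeta$. By Step 2, $r=2$, and $K_\zeta/R_\zeta$ is a
hyperbolic plane over any field over which $\zeta$ is defined. Over such a
field, $V$ is the orthogonal sum of six hyperbolic planes, $K_\zeta/R_\zeta$,
and $E_\zeta/R_\zeta$. Comparing determinants shows that $E_\zeta/R_\zeta$ is
hyperbolic too. The quadratic form $\ip ww$ on $E_\zeta$ is therefore a product
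of two linear forms. These span lines $L_1(\zeta),L_2(\zeta)\subset E_\zeta^*$
that depend rationally on $\zeta\in Q$.

Fix a generic real $x$. Apply this over the fraction field of the graded
factorial ring $\R[K_x]/(\ip aa)$. By Gauss's lemma,
$$|M^x_aw|^2=|a|^2g(w)+\phi_1(a;w)\phi_2(a;w)\qquad(a\in K_x,\ w\in E_x),$$
where the $\phi_i$ are real, linear in $w$, and homogeneous in $a$ of degrees
adding up to $2$. The degrees cannot both be $1$. For in that case the form in
Lemma \ref{rank} would be a multiple of $|a|^2$ plus a product of two real
linear forms on $\R^8$. When such a form is semidefinite, singular, and not
zero, its rank is $1$ or $7$.

So one factor does not depend on $a$. Real points are Zariski dense. Hence,
after renumbering, the line
$$\mathcal L_x=(M^x_\zeta)^{t}L_1(\zeta)\subset E_x^*$$
depends only on $x$, for generic $(x,\zeta)\in B$; here the superscript $t$
denotes the transpose. These lines define a saturated subsheaf
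$\mathcal L\subset\cF^*\cong\cF$ of rank one, which is a line bundle. Let
$Z'\supset Z$ be a closed set of codimension at least $2$ outside which
$\mathcal L$ is a subbundle.

Let $(x,\zeta)\in B$ be generic, and let $\zeta'$ be the other null point of
the line $x\zeta$. The map $(x,\zeta)\mapsto(x,\zeta')$ is an involution of
$B$, so $\zeta'$ is also generic in $Q$, and the line lies in $U$. The two
trivializations $M^x$ and $M^\zeta$ of $\cF$ on this line differ by a constant
map. It follows that $M^\zeta_x=(M^x_\zeta)^{-1}$. Thus, in the trivialization
$M^\zeta$ over $\PP(K_\zeta)$, the line $\mathcal L_x$ is the constant line
$L_1(\zeta)$.

It remains to see that $Z'$ meets $\PP(K_\zeta)$ in codimension at least $2$.
Outside $Q$ this holds because the condition $x\in Z'$ has codimension at least
$2$ in $B$, and $\zeta$ is generic. The set $Q\cap\PP(K_\zeta)$ consists of two
hyperplanes. One contains $\zeta$ and the other contains $\zeta'$, so neither
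lies in $Z'$. A generic line of $\PP(K_\zeta)$ therefore avoids $Z'$, and
$\mathcal L$ has degree $0$ on it. Hence $\mathcal L\cong\cO$, and $\cF$ has a
nonzero section. This contradicts Step 1.
\end{proof}

\begin{proof}[The Proof of Theorem \ref{proj}]
We apply the lemmas to $J=P\neq0$. Note first that a quadratic projector of
rank at most $8$ is linear if and only if its sheaf $\cF$ is trivial. If $\cF$
is trivial, choose a $\Lambda$-orthonormal basis of real sections $A_ix$. For
unit $x$ these vectors form an orthonormal basis of $E_x\subset x^\perp$, so
the $A_i$ are anticommuting orthogonal complex structures. Conversely, the
$A_i$ of a linear projector define a generically injective map
$\cO^\nu\to\cF$. It is an isomorphism, because $\cF$ is reflexive and
$c_1(\cF)=0$.

If $\nu\le7$ and $\cF$ is not trivial, Lemma \ref{exc}(i) shows that
$\pi^{-1}(\Sigma)$ contains a divisor, which is exceptional. By Lemma
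\ref{exc}(ii), this settles the case $\nu\le6$.

Let $\nu=7$, and use primes for the objects attached to the projector $I-P$, of
rank $8$. Thus $E'_x=K_x\cap x^\perp$ when $x$ is not null. Suppose that
neither $\cF$ nor $\cF'$ is trivial. The natural map
$\cO(-1)\oplus\cE\to\cK'$ is an isomorphism, since it is generically invertible
and both sides are reflexive with $c_1=-8$. So $c_2(\cK'(1))=c_2(\cF)$. Lemma
\ref{sheaf} now gives
$$c_2(\cF)=c_2(\cF')=4,\qquad\deg\theta=2.$$
It also shows that $\cO(-1)\oplus\cE$ is a subbundle of $\cO^{16}$ outside a
closed set $Z_0\supset\Sigma$ of codimension at least $3$ in $\PP$. A point
$\zeta\notin Z_0$ therefore lies in $U$ and satisfies $\zeta\notin E_\zeta$.

Consider the prime divisor $D=\{\ip x\zeta=0\}$ of $B$. Suppose that
$(x,\zeta)\in D$ and $\zeta\notin Z_0$. Since $P(\zeta)^2=0$, the space
$E_\zeta\oplus\C\zeta$ is isotropic of dimension $8$, so it is its own
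orthogonal complement. It then contains $x$, which is not null. This is absurd.
Hence $\pi(D)\subset Z_0$, and $D$ is the only exceptional divisor. By Lemma
\ref{exc}(i), $\ker h_x=E'_x$ for generic $x$. By \eqref{chow} and continuity,
\begin{equation}\label{zero}
\theta(a\wedge b)=0\qquad\text{for all real }x\ne0\text{ and }a,b\in E'_x.
\end{equation}

From here on all vectors are real and nonzero. Since $\theta\ge0$, the zeros of
$b\mapsto\theta(a\wedge b)$ form a subspace $N_a$. For generic $a$, formula
\eqref{chow} gives $\theta(a\wedge b)=h_a(a)^2|b|^2\ne0$ for $b\in E'_a$. So
$\dim N_a\le8$. If $x\in E'_a$, then $a\in E'_x$, and \eqref{zero} gives
$E'_x=N_a$. In particular $N_a$ is orthogonal to every $x\in E'_a$, so it
equals $\ell_a:=\R a\oplus E_a$. By continuity,
$$E'_x=\ell_a\qquad\text{for every }a\text{ and every }x\in E'_a.$$
If $b\in\ell_a$, it follows that $E'_a\subset E'_b$, and so $\ell_b=\ell_a$.

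The spaces $\ell_a$ thus fibre $S^{15}$ by great $7$-spheres. Let $\ell,\ell'$
be two of them, and let $a\in\ell$, $b\in\ell'$ be unit vectors. By
\eqref{sym},
$$|\mathrm{pr}_\ell\, b|^2=\ip ab^2+\ip{P(a)b}{b}=|\mathrm{pr}_{\ell'}\,a|^2.$$
The left side does not depend on $a$, and the right side does not depend on
$b$. So any two fibres are parallel, that is, at constant distance. A fibration
of a round sphere by parallel great spheres is congruent to a Hopf fibration
\cite{GWZ}. Hence $P$ is octonionic.
\end{proof}

\begin{proof}[The Proof of Theorem \ref{main}]
By Theorem \ref{quad}, an Osserman operator is a sum $\sum\mu_\alpha P_\alpha$,
where the $P_\alpha$ are mutually orthogonal quadratic projectors with sum $I$.
The complex structures belonging to two orthogonal linear projectors
anticommute. So there is a Clifford structure whenever all but at most one of
the $P_\alpha$ are linear. By Theorem \ref{proj}, only the multiplicities
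$(7,8)$ and $(7,7,1)$ need attention, and that theorem settles the first case.

In the second case let $P_3$, of rank one, be given by the complex structure
$A$, and apply Theorem \ref{proj} to $P_1$. If $P_1$ is linear, we are done.
Suppose that $P_2+P_3$ is linear, given by $A_1,\dots,A_8$. Then $Ax$ is a
section of the trivial sheaf they span. After an orthogonal change of basis
$A=A_8$, so $P_2$ is linear.

Finally, suppose that $P_1$ is octonionic. The octonion lines are
$\{(u,mu)\}$, $m\in\mathbb O$, and $0\oplus\mathbb O$. The form $\ip{Ax}{y}$
vanishes on each of them. The two coordinate lines give $A(u,v)=(-C^Tv,Cu)$ for
a real linear map $C$. The others give $(Cu)\bar v=(Cv)\bar u$ for all $u,v$.
Thus $Cu=b\bar u$ with $b=C1$, and $(b\bar u)\bar v=(b\bar v)\bar u$. For
orthonormal imaginary $u,v$ the two sides are opposite, so $b=0$ and $A=0$.
This is impossible.

The statements about manifolds follow from Remark \ref{reduction} and, in the
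other dimensions, from \cite{Chi,N1,N2,N3}.
\end{proof}

\begin{ex}
The second alternative in Theorem \ref{proj} cannot be dropped. The space
$\R^{16}$ carries eight anticommuting orthogonal complex structures. Let $I-P$
be the linear projector they define. Then $P$ has rank $7$. It is not linear,
since $S^{15}$ is not parallelizable. It is not octonionic, by the last
argument in the proof of Theorem \ref{main}.
\end{ex}

\begin{ex}
The count in Lemma \ref{rank} cannot by itself exclude $\dim W=8$. Let
$p:\R^8\to\R^5$ be the quaternionic Hopf map, so that $|p(a)|=|a|^2$. The
quadratic matrix
$$G(a)=2|a|^2\,\mathrm{Id}+\begin{pmatrix}0&p(a)^T\\p(a)&0\end{pmatrix}$$
has eigenvalues $1,2,2,2,2,3$ on $S^7$. Its eigenspaces vary, and all its
eigenbundles over $\R P^7$ are stably trivial. On the null cone its quadratic
form has a linear factor that does not depend on $a$. Step 3 in the proof of
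Theorem \ref{quad} turns a factor of this kind into a linear vector field on
$V$.
\end{ex}

\end{document}
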